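\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lr}{\leftrightarrow}

\begin{document}

\title[The Ising model in almost periodic media]{Conformal invariance and critical exponents for the planar Ising model in almost periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper studies the Ising model on $\Z^2$ whose couplings are a weak smooth quasi-periodic, or analytic almost periodic, perturbation of constants, with Diophantine frequencies. We prove that the critical FK interfaces converge to $\mathrm{SLE}_{16/3}$ after a linear change of coordinates. We also prove that the exponents of the spontaneous magnetization, susceptibility, correlation length, two-point function and critical isotherm keep the values $1/8$, $7/4$, $1$, $1/4$ and $15$, as the Harris--Luck criterion predicts. The proof rests on an almost periodic solution of the fermionic propagation equation, which is constructed by a KAM scheme.
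\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main results}

The solution of the planar Ising model by Onsager and Yang \cite{On,Ya} raised the question of how much of its critical behavior depends on the homogeneity of the medium. For constant couplings on $\Z^2$ the critical exponents are known, and the critical interfaces of the Fortuin--Kasteleyn (FK) representation converge to $\mathrm{SLE}_{16/3}$ \cite{Sm,CDHKS}.

Two classes of inhomogeneous media are well understood. For the integrable couplings of isoradial graphs, conformal invariance was proved in \cite{CS}, and universality of spin correlations in \cite{CIM}. For periodic couplings, Chelkak \cite{Ch} proved convergence to $\mathrm{SLE}_{16/3}$ by means of s-embeddings. Mahfouf \cite{Ma1,Ma2} then obtained crossing estimates on much more general s-embeddings, and applied them to random couplings whose disorder vanishes with the mesh.

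Much less is known for an aperiodic medium of fixed strength. Extending the criterion of Harris \cite{Ha}, Luck \cite{Lu} predicted in 1993 that a weak modulation with bounded fluctuations does not change the universality class. Smooth quasi-periodic modulations with Diophantine frequencies are the basic example. Layered media, which vary in one direction only, can be treated with products of $2\times2$ matrices; see for instance \cite{Tr}. The first result for a general modulation in both directions is due to Gallone and Mastropietro \cite{GM}. By a renormalization group analysis, they showed that the specific heat and the energy correlations keep their exponents under weak analytic quasi-periodic disorder. These observables are local in the fermionic variables, whereas spins and interfaces are not. As far as we know, the magnetic exponents and conformal invariance have remained open.

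We settle both questions here. Let $d\in\mathbb N\cup\{\infty\}$ and $\alpha_1,\alpha_2,\theta\in\T^d$, and write $x\alpha=x_1\alpha_1+x_2\alpha_2$ for $x\in\Z^2$. Given positive continuous functions $J=(J_1,J_2)$ on $\T^d$, consider the Ising model with Gibbs weight
\begin{equation}\label{model}
\exp\Big(\beta\sum_{x\in\Z^2}\sum_{j=1,2}J_j(\theta+x\alpha)\,\sigma_x\sigma_{x+e_j}+h\sum_{x\in\Z^2}\sigma_x\Big).
\end{equation}
Its infinite volume plus state is denoted by $\la\cdot\ra_{\beta,h}$, and we omit $h$ when $h=0$. A \emph{Dobrushin domain} is a simply connected discrete domain whose boundary consists of one wired arc and one free arc. Its \emph{interface} separates the FK cluster of the wired arc from the dual cluster of the free arc.

\begin{Definition}\label{class}
We say that \eqref{model} is in the \emph{Onsager class} if there are $\beta_c>0$ and an invertible real linear map $T:\R^2\to\mathbb C$, both independent of $\theta$, with the following properties.
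\begin{enumerate}
\item $\la\sigma_x\ra_\beta=0$ for $\beta\le\beta_c$, and $\la\sigma_x\ra_\beta>0$ for $\beta>\beta_c$.
\item Let $\beta=\beta_c$. Consider Dobrushin domains of $\delta T\Z^2$ whose two arcs converge as curves, when $\delta\to0$, to two complementary boundary arcs of a Jordan domain. Then their interfaces converge in law to chordal $\mathrm{SLE}_{16/3}$ in that domain.
\item As $|x-y|\to\infty$ and as $h\searrow0$,
$$\la\sigma_x\sigma_y\ra_{\beta_c}=|x-y|^{-1/4+o(1)},\qquad \la\sigma_x\ra_{\beta_c,h}=h^{1/15+o(1)}.$$
\item As $\beta\searrow\beta_c$, one has $\la\sigma_x\ra_\beta=(\beta-\beta_c)^{1/8+o(1)}$. As $\beta\nearrow\beta_c$, for each $k\ge0$,
$$\sum_{y\in\Z^2}|y-x|^k\la\sigma_x\sigma_y\ra_\beta=(\beta_c-\beta)^{-7/4-k+o(1)}.$$
\end{enumerate}
All terms $o(1)$ are uniform in $x$ and $\theta$.
\end{Definition}

\begin{Remark}
The case $k=0$ in (4) is the susceptibility. Together with $k=2$, it gives the exponent $1$ for the second moment correlation length.
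\end{Remark}

For $k\in\Z^d$ set $\|k\alpha\|=\max_{j}\operatorname{dist}(k\cdot\alpha_j,\Z)$. When $d<\infty$, we write $\alpha\in\mathrm{DC}_d(\gamma,\tau)$ if $\|k\alpha\|\ge\gamma|k|^{-\tau}$ for all $k\ne0$. For any $\tau>d/2$, almost every $\alpha$ satisfies this with some $\gamma>0$. Let
$$\|f\|_s=\sum_k(1+|k|)^s|\hat f(k)|,$$
which is controlled by the $C^{s'}$ norm when $s'>s+d/2$. Our main result is the following.

\begin{Theorem}\label{main}
Let $\alpha\in\mathrm{DC}_d(\gamma,\tau)$ and $s>2\tau$, and let $J^0=(J^0_1,J^0_2)$ be positive constants. There is $\epsilon=\epsilon(J^0,\gamma,\tau,s)>0$ such that \eqref{model} is in the Onsager class whenever $\|J-J^0\|_s\le\epsilon$.
\end{Theorem}

No symmetry, self-duality or integrability is assumed. The theorem does not address strong or discontinuous modulations. It also gives the exponents only up to $o(1)$, so it does not contain the finer asymptotics of the energy in \cite{GM}.

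\subsection{Applications}

A typical example is the cosine modulation in both directions.

\begin{Corollary}\label{cos}
Let $a_1,a_2$ be Diophantine numbers, and give the edges $\{x,x+e_j\}$, $j=1,2$, the coupling
$$1+\kappa\cos2\pi(\theta_1+x_1a_1)+\kappa\cos2\pi(\theta_2+x_2a_2).$$
If $|\kappa|$ is small enough, the model is in the Onsager class.
\end{Corollary}

The method also covers media with infinitely many frequencies. For $d=\infty$, the index $k$ runs over the finitely supported integer sequences, and $|k|=\sum_{i\ge1}i|k_i|$. Following Bourgain \cite{Bo}, we write $\alpha\in\mathrm{DC}_\infty(\gamma,\tau)$ if
$$\|k\alpha\|\ge\gamma\prod_{i\geq1}\big(1+(i|k_i|)^\tau\big)^{-1}\quad\text{for all }k\neq0.$$

\begin{Corollary}\label{ap}
Let $\alpha\in\mathrm{DC}_\infty(\gamma,\tau)$ and $r>0$. There is $\epsilon=\epsilon(J^0,\gamma,\tau,r)>0$ such that \eqref{model} is in the Onsager class whenever $\sum_ke^{r|k|}|\widehat{J-J^0}(k)|\le\epsilon$.
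\end{Corollary}

We now describe the proof. Its starting point is an idea which Liang, Wang, Zhou and Zhou \cite{LWZZ} used to construct Fisher--KPP fronts, and which has a precursor in Kozlov's work on ground states \cite{Ko}. They run a KAM scheme at one distinguished energy, the edge of the spectrum, where the rotation number makes the exclusion of parameters unnecessary. The conjugacy is close to the identity, so it yields a \emph{positive} almost periodic solution of the linear equation. That solution then governs the nonlinear problem.

We apply this idea to the linear equation satisfied by the Ising fermions, with the temperature in the role of the energy. In two dimensions there is no cocycle and no rotation number. Instead, an orthogonality identity removes three of the four obstructions at each KAM step, and the choice of $\beta$ removes the last one. The result is a matrix solution $B$ close to the identity, which we use twice. First, it defines positively oriented tiles that form an s-embedding, to which the theorem of \cite{Ch} applies. Second, conjugation by $B$ reveals a spectral gap of order $|\beta-\beta_c|$, which identifies the correlation length.

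The classical formulas for the magnetization are not available here. We derive the exponent $1/8$ from SLE, in the spirit of \cite{LSW,Wu}. To do so with chordal interfaces alone, we use the GHS inequality to find a boundary arc that can be made free at negligible cost.

\subsection{Structure of the paper}

Section 2 collects the known results that we need. In Section 3 we assume that the solution $B$ exists and study the linear problem. Section 4 deduces that the model is in the Onsager class. In Section 5 we construct $B$ and complete the proofs of Theorem \ref{main} and the applications.

\section{Preliminaries}

\subsection{The FK representation and correlation inequalities}

Let $\Lambda_n(x)=(x+[-n,n]^2)\cap\Z^2$. We write $K_e=\beta J_e$ for the coupling of an edge $e=vv'$, and $\sigma_e=\sigma_v\sigma_{v'}$. The FK measure $\phi^\xi_\Lambda$ with boundary condition $\xi$ gives a configuration $\omega$ the weight $2^{\#\text{clusters}}\prod_e(e^{2K_e}-1)^{\omega_e}$. Here $\xi=1$ means wired and $\xi=0$ means free, and $\phi_\beta$ is the infinite volume wired measure.

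We use freely the FKG and Griffiths inequalities, the domain Markov property, comparison of boundary conditions, duality and the Edwards--Sokal coupling \cite{Gr}. In particular, with $p_e=1-e^{-2K_e}$ and $e\neq e'$,
\begin{equation}\label{ES}
\phi[\omega_e]=\tfrac12p_e(1+\la\sigma_e\ra),\qquad \operatorname{Cov}(\omega_e,\omega_{e'})=\tfrac14p_ep_{e'}\operatorname{Cov}(\sigma_e,\sigma_{e'}).
\end{equation}

\begin{Lemma}[\cite{GHS,Le}]\label{ineq}
For ferromagnetic Ising models on a finite graph the following hold.
\begin{enumerate}
\item If all external fields $h_y$ are nonnegative, then $\partial_{h_y}\partial_{h_z}\la\sigma_x\ra\le0$.
\item If the couplings of $\la\cdot\ra$ are at least those of $\la\cdot\ra'$, then for every edge $e=yy'$,
$$\big|\la\sigma_x\sigma_y\ra\la\sigma_x\sigma_{y'}\ra'-\la\sigma_x\sigma_{y'}\ra\la\sigma_x\sigma_y\ra'\big|\le\la\sigma_e\ra-\la\sigma_e\ra'.$$
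\end{enumerate}
\end{Lemma}

\subsection{The propagation equation}

A \emph{corner} is a pair $(v,w)$, where $v\in\Z^2$ and $w=v+(\pm\frac12,\pm\frac12)$ is a dual vertex. For a function $X$ on corners, let $X_1(v),\dots,X_4(v)$ be its values in the directions NE, NW, SW, SE. Put $c_j(x)=\tanh2K_e$ and $s_j(x)=1/\cosh2K_e$ for $e=\{x,x+e_j\}$, so that $c_j^2+s_j^2=1$. For $Y=(X_2,X_4)$ define
\begin{align*}
U_1Y(x)&=\begin{pmatrix}c_1(x)X_2(x+e_1)+s_1(x)X_4(x)\\ s_1(x-e_1)X_2(x)-c_1(x-e_1)X_4(x-e_1)\end{pmatrix},\\
U_2Y(x)&=\begin{pmatrix}s_2(x)X_2(x)+c_2(x)X_4(x+e_2)\\ c_2(x-e_2)X_2(x-e_2)-s_2(x-e_2)X_4(x)\end{pmatrix}.
\end{align*}
The \emph{propagation equation} is
\begin{equation}\label{prop}
(X_1,X_3)=U_1Y=U_2Y.
\end{equation}
It reduces to $DY=0$, where $D=U_1-U_2$.

Each edge carries two of the scalar equations in \eqref{prop}. Let $e=vv'$ with $v'=v+e_j$, and let $ww'$ be its dual edge, with $w=v+(\frac12,\frac12)$. If $p,q,q',p'$ are the values of $X$ at $(v,w),(v',w),(v,w'),(v',w')$, these equations are
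\begin{equation}\label{quad}
p=c_jq+s_jq',\qquad \pm p'=s_jq-c_jq'.
\end{equation}
In particular, $U_1$ and $U_2$ are orthogonal operators. In the literature the equation is written for spinors on a double cover of the set of corners. Our signs correspond to the section given by the square roots \eqref{X0} below.

The two-point function of the Kadanoff--Ceva fermions has the following standard properties. The last inequality is the Pfaffian rule for four fermions.

\begin{Lemma}[\cite{KC,CCK}]\label{KC}
Consider the Ising model in a box with arbitrary positive couplings, zero field, and plus or free boundary conditions. There is a real function $G(a,b)$ of pairs of interior corners, with $|G|\le1$, such that:
\begin{enumerate}
\item $G(\cdot,b)$ satisfies \eqref{quad} at every interior edge, provided that $G(b,b)$ is read as $+1$ for one of the two edges at $b$ and as $-1$ for the other;
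\item if $a=(v,w)$ and $b=(v',w)$ are corners of $e=vv'$, then $\la\sigma_e\ra=\pm G(a,b)$;
\item if $a',b'$ are chosen likewise for an edge $e'$ at distance at least $2$ from $e$, then
$$|\operatorname{Cov}(\sigma_e,\sigma_{e'})|\le|G(a,a')G(b,b')|+|G(a,b')G(b,a')|.$$
\end{enumerate}
The signs in (1) and (2) do not depend on the couplings, the box or the boundary conditions.
\end{Lemma}

\subsection{Flat s-embeddings}

An \emph{s-embedding} of the model is a map $\cS$ from the primal and dual vertices to $\mathbb C$ with two properties. The quadrilaterals $\cS(v)\cS(w)\cS(v')\cS(w')$ tile the plane. Each of them has an inscribed circle, whose center $z$ satisfies
\begin{equation}\label{weights}
\sinh^22K_e=\frac{|z-\cS(w)|\,|z-\cS(w')|}{|z-\cS(v)|\,|z-\cS(v')|}.
\end{equation}
The rule $\cQ(w)-\cQ(v)=|\cS(w)-\cS(v)|$ on corners then defines a real function $\cQ$ up to a constant. We call $\cS$ \emph{flat} if the side lengths are bounded above and below, the angles are bounded below, and $\cQ$ is bounded. After scaling by $\delta$, these are the assumptions $\textsc{Unif}(\delta)$ and $\textsc{Flat}(\delta)$ of \cite{Ch}.

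\begin{Theorem}[Chelkak {\cite[Section 1]{Ch}}]\label{chelkak}
For Ising models with flat s-embeddings obeying fixed bounds, the following hold.
\begin{enumerate}
\item There are $L_0,p_0>0$ such that every square annulus with radii $L\ge L_0$ and $3L$ contains an open circuit around its hole with probability at least $p_0$, under free boundary conditions. The same is true for the dual model.
\item Let uniformly bounded Dobrushin domains, drawn on embeddings $\delta\cS_\delta$, converge in the Carath\'eodory sense to a domain with two distinct marked prime ends. Map them conformally onto the unit disc, with the normalization at a fixed interior point. Then the images of the interfaces converge in law, uniformly up to reparametrization, to chordal $\mathrm{SLE}_{16/3}$.
\end{enumerate}
\end{Theorem}

Part (2) is the consequence, through \cite{KS,CDHKS}, of part (1) and of the convergence of the fermionic observable proved in \cite{Ch}.

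\subsection{SLE seen from an interior point}

Run chordal $\mathrm{SLE}_{16/3}$ in the unit disc, parametrized so that the conformal radius at $0$ is $e^{-t}$. Let $\vartheta_t$ be $2\pi$ times the harmonic measure of the free side. By \cite{SW},
$$d\vartheta_t=\tfrac23\cot(\vartheta_t/2)\,dt+\sqrt{16/3}\,dW_t$$
until the exit time $t_*$ from $(0,2\pi)$, where $W$ is a Brownian motion. The component of $0$ in the complement of the whole curve has conformal radius $e^{-t_*}$. It lies on the wired side exactly when $\vartheta_{t_*}=0$. Set
$$g_\lambda(\vartheta)=\E_\vartheta\big[e^{\lambda t_*};\ \vartheta_{t_*}=0\big].$$

\begin{Lemma}\label{sle}
For $0<\lambda\ne1/8$ there is $c_\lambda>0$ such that, for small $\vartheta$,
$$g_\lambda(\vartheta)\le1-c_\lambda\sqrt\vartheta\ \text{ if }\lambda<\tfrac18,\qquad g_\lambda(\vartheta)\ge1+c_\lambda\sqrt\vartheta\ \text{ if }\lambda>\tfrac18.$$
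\end{Lemma}

\begin{proof}
Both $f(\vartheta)=\sqrt{\cos(\vartheta/4)}$ and $f(2\pi-\vartheta)$ solve
$$\tfrac83f''+\tfrac23\cot(\vartheta/2)f'+\tfrac18f=0.$$
Their sum lies in $[1,2]$, so optional stopping gives $\E e^{t_*/8}\le2$. By dominated convergence, $g_{1/8}=f=1-O(\vartheta^2)$.

The scale function of $\vartheta_t$ has derivative $\sin(\vartheta/2)^{-1/2}$. Hence the process reaches $\pi$ before $0$ with probability at least $c\sqrt\vartheta$, and the Markov property gives $\mathbb P_\vartheta[t_*\ge1,\vartheta_{t_*}=0]\ge c'\sqrt\vartheta$. Finally, $e^{\lambda t}-e^{t/8}$ has the sign of $\lambda-1/8$, and it is bounded away from zero for $t\ge1$.
\end{proof}

\section{Properties of the Linear Problem}

\subsection{The homogeneous operator and the standing hypothesis}

Define $\beta^0$ by $\sinh(2\beta^0J^0_1)\sinh(2\beta^0J^0_2)=1$. For these couplings, $c_1=s_2=\sin\varphi$ and $s_1=c_2=\cos\varphi$ for some $\varphi\in(0,\pi/2)$. Both $U_1$ and $U_2$ act on constant vectors by the orthogonal matrix $P$ below, so the corresponding operator $D^0$ annihilates constants. The derivative $\partial_\beta D$ acts on constant vectors by $Z$:
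$$P=\begin{pmatrix}\sin\varphi&\cos\varphi\\ \cos\varphi&-\sin\varphi\end{pmatrix},\qquad Z=\mu\begin{pmatrix}\cos\varphi&-\sin\varphi\\ -\sin\varphi&-\cos\varphi\end{pmatrix}=\mu P\begin{pmatrix}0&-1\\1&0\end{pmatrix},$$
where $\mu=2J_1^0\cos\varphi+2J_2^0\sin\varphi>0$.

For real $m$, the Fourier symbol of $D^0+mZ$ is $\left(\begin{smallmatrix}a&b\\ \bar b&-\bar a\end{smallmatrix}\right)$, with
$$a=(e^{i\xi_1}-1)\sin\varphi+m\mu\cos\varphi,\qquad b=(1-e^{i\xi_2})\cos\varphi-m\mu\sin\varphi.$$
This is $(|a|^2+|b|^2)^{1/2}$ times a unitary matrix. Since $|ue^{i\xi}-v|^2=(u-v)^2+uv|e^{i\xi}-1|^2$ for real $u,v$, we have for small $|m|$
\begin{equation}\label{symbol}
|a|^2+|b|^2\asymp m^2+|e^{i\xi_1}-1|^2+|e^{i\xi_2}-1|^2 .
\end{equation}

A \emph{weight} is an even submultiplicative function $\varpi\ge1$ of $k$ with $\varpi(0)=1$. The norm $|f|_\varpi=\sum_k\varpi(k)|\hat f(k)|$ defines a translation invariant Banach algebra. We identify a function $f$ on $\T^d$ with the sequence $f(\theta+x\alpha)$. Then $D=D_{\beta,J}$ acts on functions on $\T^d$, and on matrices column by column. Its coefficients are convergent power series in translates of $\beta J-\beta^0J^0$. Thus they depend smoothly on $(\beta,J)$ near $(\beta^0,J^0)$ in each of these algebras, with bounds independent of the weight.

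In Sections 3 and 4 we assume the following, where $\epsilon_0=\epsilon_0(J^0)$ is sufficiently small.

\medskip
\noindent\textbf{(H)} \emph{There are a weight $\varpi$ with $\inf_{k\ne0}\varpi(k)\|k\alpha\|>0$, a number $\beta_*$, and a real $2\times2$ matrix function $B$ on $\T^d$, such that}
$$D_{\beta_*,J}B=0,\qquad |J-J^0|_\varpi+|\beta_*-\beta^0|+|B-I|_\varpi\le\epsilon_0 .$$

\subsection{Construction of the embedding}

\begin{Proposition}\label{embed}
At $\beta=\beta_*$ the model has a flat s-embedding with $\cS(x)=Tx+O(1)$, where $T$ is linear and invertible. The map $T$ and all the bounds are independent of $\theta$.
\end{Proposition}

\begin{proof}
Let $\zeta=e^{i\varphi/2}$. The homogeneous equation has the constant solution
\begin{equation}\label{X0}
X^0=(\zeta,\ i\bar\zeta,\ i\zeta,\ \bar\zeta).
\end{equation}
Let $X$ be the solution of \eqref{prop} at $\beta_*$ with $(X_2,X_4)=B\,(i\bar\zeta,\bar\zeta)^\top$. Then $|X-X^0|_\varpi\le C\epsilon_0$. Define
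$$\cS(w)-\cS(v)=X(v,w)^2,\qquad \cQ(w)-\cQ(v)=|X(v,w)|^2 .$$
These definitions are consistent, because \eqref{quad} gives $p^2+p'^2=q^2+q'^2$ and $|p|^2+|p'|^2=|q|^2+|q'|^2$.

\textbf{Step 1: The tiling.} The solution $X^0$ gives the tiling by unit rhombi for which $\cS(x)=2x_1\cos\varphi+2ix_2\sin\varphi$. Cut each rhombus into two triangles, and map them affinely to the triangles defined by $X$. The differential of this map is within $C\epsilon_0$ of the identity, so the map is a homeomorphism of the plane. Hence the new quadrilaterals tile the plane, are convex, and are uniformly close to the rhombi in shape. The second identity above says that the two sums of opposite sides agree, so each quadrilateral has an inscribed circle.

Put $z=\cS(w)-c_jpq$. By \eqref{quad},
$$z-\cS(v)=s_jpq',\qquad z-\cS(v')=\pm s_jqp',\qquad z-\cS(w')=\pm c_jq'p'.$$
Thus $(z-\cS(w))^2$ is a positive multiple of $(\cS(v)-\cS(w))(\cS(v')-\cS(w))$. This means that $z$ lies on the bisector at $\cS(w)$. In the same way it lies on the bisector at $\cS(v)$, so it is the center of the circle. The right side of \eqref{weights} equals $c_j^2/s_j^2=\sinh^22K_e$, as required.

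\textbf{Step 2: Bounded fluctuations.} We have $\cS(x+e_j)-\cS(x)=f_j(\theta+x\alpha)$, where $|f_j|_\varpi<\infty$ and $f_1(\cdot+\alpha_2)-f_1=f_2(\cdot+\alpha_1)-f_2$. For $k\ne0$ set
$$\hat g(k)=\hat f_j(k)/(e^{2\pi ik\cdot\alpha_j}-1),$$
choosing the $j$ with the larger denominator. By (H), $\sum|\hat g(k)|<\infty$. The relation between $f_1$ and $f_2$ gives $f_j=\hat f_j(0)+g(\cdot+\alpha_j)-g$ for both $j$.

Therefore, with suitable additive constants, $\cS(x)=Tx+O(1)$ where $Te_j=\hat f_j(0)$. The same argument gives $\cQ(x)=\operatorname{Re}(\bar\nu\,Tx)+O(1)$. The map $T$ is close to that of the rhombic tiling, and $|\nu|\le C\epsilon_0$.

\textbf{Step 3: Flatness.} We remove $\nu$ as is done for periodic graphs in \cite{Ch}. The equation \eqref{prop} has real coefficients, so $X+\kappa\bar X$ is also a solution. Its function $\cQ$ is $(1+|\kappa|^2)\cQ+2\operatorname{Re}(\bar\kappa\cS)$. This is bounded if $2\kappa/(1+|\kappa|^2)=-\nu$, an equation which has a solution $\kappa=O(\epsilon_0)$. Steps 1 and 2 apply to the new solution as well.
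\end{proof}

\subsection{The spectral gap}

From now on $\beta=\beta_*+m$ with $|m|\le\epsilon_0$, and $D_\beta=D_{\beta,J}$. Write $DY(x)=\sum_{|n|\le1}A_n(x)Y(x+n)$. We have the identity
\begin{equation}\label{gauge}
\begin{gathered}
D(BF)=(DB)F+\mathcal NF,\\
\mathcal NF(x)=\sum_{|n|=1}A_n(x)B(x+n)\big(F(x+n)-F(x)\big).
\end{gathered}
\end{equation}
For the homogeneous critical model with $B=I$, one has $\mathcal N=D^0$. In general, $\mathcal N-D^0$ is small and involves only the differences of $F$. Let $\Delta$ be the discrete Laplacian.

\begin{Lemma}\label{gap}
For $F\in\ell^2(\Z^2;\mathbb C^2)$,
\begin{equation}\label{coercive}
\|(m^2-\Delta)^{1/2}F\|\le C\|D_\beta(BF)\|.
\end{equation}
Moreover, if $D_\beta Y=0$ on $\Lambda_r(x)$ and $|Y|\le4$ on $\Lambda_{r+1}(x)$, then $|Y(x)|\le Cre^{-c|m|r}$.
\end{Lemma}

\begin{proof}
By (H), $D_\beta B=(D_\beta-D_{\beta_*})B=m(Z+O(\epsilon_0))$. So \eqref{gauge} gives
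$$\|D_\beta(BF)-(D^0+mZ)F\|\le C\epsilon_0\|(m^2-\Delta)^{1/2}F\|,$$
and \eqref{coercive} follows from \eqref{symbol}. In particular $|m|\|Y\|\le C\|D_\beta Y\|$ on $\ell^2$.

Apply this to $\chi Y$, where $\chi$ equals $1$ on $\Lambda_n(x)$, vanishes outside $\Lambda_{n+L}(x)$, and has differences at most $1/L$. For $n+L<r$ we get
$$|m|\,\|Y\|_{\ell^2(\Lambda_n(x))}\le CL^{-1}\|Y\|_{\ell^2(\Lambda_{n+L+1}(x))}.$$
Take $L=\lceil2C/|m|\rceil$ and iterate.
\end{proof}

The gap has two consequences. The first concerns distances larger than $1/|m|$.

\begin{Proposition}\label{mix}
Let $e$ be an edge at $v$. Let $\la\cdot\ra$ and $\la\cdot\ra'$ be plus or free states at $\beta$, in boxes containing $\Lambda_r(v)$. Then $|\la\sigma_e\ra-\la\sigma_e\ra'|\le Cre^{-c|m|r}$.
\end{Proposition}

\begin{proof}
Take corners $a,b$ of $e$ as in Lemma \ref{KC}(2). In the difference $G(\cdot,b)-G'(\cdot,b)$, the discontinuities at $b$ cancel. So this difference is bounded by $2$ and solves \eqref{prop} on $\Lambda_{r-3}(v)$. Now apply Lemma \ref{gap}.
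\end{proof}

The second concerns distances smaller than $1/|m|$.

\begin{Proposition}\label{stable}
Fix $\epsilon>0$ and $\ell\ge2$. Let $|m|>0$ be small enough, let $n\le|m|^{-1+\epsilon}$, and let $\mathcal A$ be an event depending on the edges of $\Lambda=\Lambda_n(x)$. Then
$$\phi_\beta[\mathcal A]\le e^\ell\max_\xi\phi^\xi_{\Lambda,\beta_*}[\mathcal A]^{1-1/\ell},\qquad \min_\xi\phi^\xi_{\Lambda,\beta_*}[\mathcal A]\le e^\ell\phi_\beta[\mathcal A]^{1-1/\ell}.$$
\end{Proposition}

\begin{proof}
Let $\phi_0$ be the infinite volume wired measure with couplings $\beta_*J_e$ in $\Lambda$ and $\beta J_e$ elsewhere. Then $d\phi_\beta$ is proportional to $e^Hd\phi_0$, where $H=\sum_{e\subset\Lambda}\lambda_e\omega_e$ and $|\lambda_e|\le C|m|$. Put
$$\psi(t)=\log\phi_0[e^{tH}],\qquad d\phi_t=e^{tH-\psi(t)}d\phi_0.$$
For $|t|\le\ell$, the measure $\phi_t$ is an FK measure. Its operator is $D_\beta+V$, where $V$ has norm at most $C\ell|m|$ and involves only sites of $\Lambda'=\Lambda_{n+3}(x)$.

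Let $G$ be a subsequential infinite volume limit of the functions of Lemma \ref{KC}, for these couplings and plus boundary conditions. For a corner $b$ of an edge of $\Lambda$, let $Y_b$ consist of the components $(X_2,X_4)$ of $G(\cdot,b)$. Then
$$D_\beta Y_b=f_b-VY_b,$$
where $f_b$ is bounded and supported within a bounded distance of $b$. By Lemma \ref{gap}, $Y_b$ decays exponentially, so it lies in $\ell^2$.

Let $\mathcal G$ be the operator with columns $Y_b$, and let $\mathfrak h$ be the Hilbert--Schmidt norm of $1_{\Lambda'}\mathcal G$. The last equation gives $\|D_\beta\mathcal G\|\le C(1+\ell|m|\mathfrak h)$ in operator norm. By \eqref{coercive},
$$\mathfrak h\le C\|1_{\Lambda'}(m^2-\Delta)^{-1/2}\|_{\mathrm{HS}}\,\|D_\beta\mathcal G\|\le Cn\sqrt{\log(1/|m|)}\,(1+\ell|m|\mathfrak h).$$
Since $n|m|\le|m|^\epsilon$, we obtain $\mathfrak h^2\le Cn^2\log(1/|m|)$ for small $|m|$.

By \eqref{prop}, the components $X_1,X_3$ obey the same bound. Then \eqref{ES} and Lemma \ref{KC}(3) give, for $|t|\le\ell$,
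$$0\le\psi''(t)=\operatorname{Var}_{\phi_t}H\le Cm^2n^2\log(1/|m|)\le1.$$
H\"older's inequality now yields
$$\phi_1[\mathcal A]\le\phi_0[\mathcal A]^{1-1/\ell}e^{\psi(\ell)/\ell-\psi(1)}\le e^\ell\phi_0[\mathcal A]^{1-1/\ell}.$$
The same holds with $\phi_0$ and $\phi_1$ exchanged, using $t=1-\ell$. Finally, $\phi_1=\phi_\beta$, and the restriction of $\phi_0$ to $\Lambda$ is a mixture of the measures $\phi^\xi_{\Lambda,\beta_*}$.
\end{proof}

\section{Critical Behavior}

In this section we prove the following criterion.

\begin{Theorem}\label{criterion}
Under \textup{(H)}, the model \eqref{model} is in the Onsager class, with $\beta_c=\beta_*$.
\end{Theorem}

Proposition \ref{embed} and Theorem \ref{chelkak}(1), with the usual FKG gluing of circuits, give the box crossing property:

\medskip
\noindent\textbf{(R)} \emph{At $\beta_*$, under any boundary conditions, an annulus $\Lambda_{2n}(x)\setminus\Lambda_n(x)$ contains an open circuit around $x$ with probability at least $c>0$. A rectangle is crossed the long way with probability bounded below in terms of its aspect ratio. The same holds for the dual model.}
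\medskip

The primal statement persists for $\beta>\beta_*$, and the dual statement for $\beta<\beta_*$.

\subsection{The magnetization in a box}

\begin{Proposition}\label{arm}
At $\beta_*$, the magnetization with plus spins outside $\Lambda_n(x)$ satisfies $\la\sigma_x\ra^+_{\Lambda_n(x)}=n^{-1/8+o(1)}$, uniformly in $x$ and $\theta$.
\end{Proposition}

\begin{proof}
Call a finite set $V\ni x$ \emph{simple} if both $V$ and $V^c$ are connected. Let $M(V)$ be the magnetization at $x$ with plus spins outside $V$. It is the wired FK probability of $x\lr V^c$, and it decreases in $V$.

The unit squares centered at the sites of $V$ form a simply connected polygon. Let $\rho(V)$ be the conformal radius at $Tx$ of its image under $T$. By Koebe's theorem, $\rho(V)\asymp\operatorname{dist}(x,V^c)$. For an arc $I$ of consecutive edges from $V$ to $V^c$, let $M(V,I)$ be the magnetization after these edges are deleted. This is the probability that $x$ is connected to the wired arc of a Dobrushin domain with free arc $I$. Below, $o_A(1)$ tends to zero as $A\to\infty$, uniformly over the sets with $\rho(V)\ge CA$.

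\textbf{Step 1: A cheap free arc.} Split the boundary edges into arcs $I_1,\dots,I_N$. Each arc acts on $V$ as a nonnegative field, so Lemma \ref{ineq}(1) gives
$$M(V)-M(V,I_i)\le M(V,I_1\cup\dots\cup I_{i-1})-M(V,I_1\cup\dots\cup I_i).$$
The right sides sum to $M(V)$. Hence one of the arcs, say $I$, satisfies
\begin{equation}\label{cheap}
M(V,I)\ge(1-1/N)M(V).
\end{equation}

\textbf{Step 2: Exploration.} Reveal the interface of $(V,I)$, and remove from $V$ the sites that touch it on its wired side. Let $E$ be the event that $x$ is on the wired side and is not removed. On $E$, the component $V'$ of $x$ in the remaining set is simple. By the Markov property, the conditional probability that $x$ is connected to the wired arc is then $M(V')$.

Let $E_A$ be the part of $E$ on which the interface avoids $\Lambda_{\rho(V)/A}(x)$. By (R), with probability $1-o_A(1)$ this box is surrounded by an open circuit inside $V$, which the interface cannot cross. By the FKG inequality, the same bound holds given that $x$ is connected to the wired arc. Therefore
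\begin{equation}\label{explore}
(1-o_A(1))M(V,I)\le\E[M(V');E_A]\le\E[M(V');E]\le M(V,I).
\end{equation}

\textbf{Step 3: Truncation.} Let $U$ be the component of $x$ in $V\cap\Lambda_{A\rho(V)}(x)$. It is simple, and
\begin{equation}\label{trunc}
\rho(U)=(1+o_A(1))\rho(V),\qquad M(U)=(1+o_A(1))M(V).
\end{equation}
The first relation follows from Koebe's growth theorem.

For the second, $M(V)\le M(U)$ by monotonicity. Conversely, declare open all edges that do not touch $V$. By (R), with probability $1-o_A(1)$ some open circuit in $\Lambda_{A\rho(V)}(x)$ surrounds both $x$ and a site of $V^c$. Such a circuit meets $V^c$. Given the outermost one, $x$ is connected to $V^c$ with probability at least $M(U)$.

\textbf{Step 4: Extremal sets are small.} Fix $0<\lambda\ne1/8$ and put $u(V)=M(V)\rho(V)^\lambda$. If $\lambda<1/8$, call $V$ \emph{extremal} when it maximizes $u$ among its simple subsets. If $\lambda>1/8$, use minimizers instead. We claim that $\rho$ is bounded on extremal sets, uniformly in $x$ and $\theta$.

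Suppose that $V_k$ are extremal and $\rho(V_k)\to\infty$. Fix $N$ and $A$, and truncate $V_k$ to $U_k$. Split the boundary of $U_k$ into $N$ arcs whose harmonic measures from $x$ tend to $1/N$, and choose one of them, $I^{(k)}$, satisfying \eqref{cheap}.

After centering at $x$ and scaling by $1/\rho(V_k)$, the Dobrushin domains $(U_k,I^{(k)})$ are uniformly bounded. Along a subsequence they converge in the Carath\'eodory sense. Drawing them with $\cS$ instead of $T$ moves points by $O(1)$ before scaling, which by Beurling's estimate does not change the limit. So Theorem \ref{chelkak}(2) applies.

The limiting curve almost surely misses the origin. Uniform convergence of the curves therefore implies convergence of the side on which $x$ lies, and Carath\'eodory convergence of the component of $x$. Thus
$$\Xi_k=\big(\rho(U_k)/\rho(U_k')\big)^\lambda1_E$$
converges in law to $e^{\lambda t_*}1_{\{\vartheta_{t_*}=0\}}$, with $\vartheta_0=2\pi/N$.

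If $\lambda<1/8$, extremality gives $M(U_k')\le u(V_k)\rho(U'_k)^{-\lambda}$. By \eqref{cheap}, \eqref{explore} and \eqref{trunc},
$$(1-o_A(1))(1-1/N)\le\limsup_k\E[\Xi_k;E_A]\le g_\lambda(2\pi/N).$$
The last step holds because $\Xi_k$ is uniformly bounded on $E_A$.

If $\lambda>1/8$, then $M(U_k')\ge u(V_k)\rho(U'_k)^{-\lambda}$. From \eqref{explore}, \eqref{trunc}, the inequality $M(U_k,I^{(k)})\le M(U_k)$ and Fatou's lemma, we get
$$1+o_A(1)\ge\liminf_k\E\,\Xi_k\ge g_\lambda(2\pi/N).$$

Let $A\to\infty$. For large $N$, each of these inequalities contradicts Lemma \ref{sle}, since $1/N=o(N^{-1/2})$. The claim follows.

\textbf{Step 5: Conclusion.} On sets with bounded $\rho$, the function $u$ is bounded above and below by positive constants. Indeed, a path of bounded length from $x$ to $V^c$ is open with probability bounded below. Among the simple subsets of $\Lambda_n(x)$, a maximizer (for $\lambda<1/8$) or a minimizer (for $\lambda>1/8$) of $u$ is extremal. Hence $M(\Lambda_n(x))\le C_\lambda n^{-\lambda}$ for every $\lambda<1/8$, and $M(\Lambda_n(x))\ge c_\lambda n^{-\lambda}$ for every $\lambda>1/8$.
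\end{proof}

Conditioning on the outermost open circuit in $\Lambda_{2n}(x)\setminus\Lambda_n(x)$ and using (R), we deduce that at $\beta_*$, uniformly in $\xi$,
\begin{equation}\label{onearm}
\phi^\xi_{\Lambda_{2n}(x)}[x\lr\partial\Lambda_n(x)]=n^{-1/8+o(1)}.
\end{equation}
Now let $n=|x-y|_\infty$. If $x\lr y$, both points are connected to distance $n/3$, in disjoint boxes. Conversely, arms from $x$ and $y$ to distance $3n$ are joined by any open circuit in $\Lambda_{2n}(x)\setminus\Lambda_n(x)$. By the FKG inequality, at $\beta_*$ and uniformly in $\xi$,
\begin{equation}\label{two}
\phi^\xi_{\Lambda_{8n}(x)}[x\lr y]=n^{-1/4+o(1)},\qquad \la\sigma_x\sigma_y\ra_{\beta_*}=n^{-1/4+o(1)}.
\end{equation}

\subsection{Beyond the correlation length}

\begin{Proposition}\label{off}
Fix $\epsilon>0$. For $|m|>0$ small enough there is $R\asymp|m|^{-1-\epsilon}$ such that, for all $x$ and $y$:
\begin{enumerate}
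\item if $m>0$, then $\phi_\beta[\Lambda_R(x)\lr\infty]\ge1/2$;
\item if $m<0$, then $\la\sigma_x\sigma_y\ra_\beta\le Ce^{-c|x-y|/R}$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $m>0$, $r=\lceil m^{-1-\epsilon}\rceil$ and $R=Ar$, where $A$ is a large integer. Take $z\in\Z^2$ and $R\le n\le5R$.

\textbf{Step 1: Uniqueness of crossings.} Let $\mathcal U(z,n)$ be the event that any two sites of $\Lambda_n(z)$ which are connected to $\partial\Lambda_{n+r}(z)$ are connected to each other in $\Lambda_{n+r}(z)$. For $x,y\in\Lambda_n(z)$, let $C^+(x,y)$ and $C^0(x,y)$ be the two-point functions in $\Lambda_{n+r}(z)$ with plus and free boundary.

The events $\{x\lr y\}$ and $\{x\lr y\}\cup\{x\text{ and }y\text{ both reach the boundary}\}$ are increasing. So, under any boundary conditions, the pair $x,y$ violates $\mathcal U(z,n)$ with probability at most $C^+(x,y)-C^0(x,y)$.

By (R) and the FKG inequality, $C^0(x,y)\ge R^{-C}$. By Lemma \ref{ineq}(2) and Proposition \ref{mix}, the ratio $C^+(x,y)/C^0(x,y)$ changes by at most $R^Ce^{-cmr}$ when $y$ moves along an edge of $\Lambda_n(z)$. It equals $1$ at $y=x$. Summing along a path and then over pairs, we find that $\mathcal U(z,n)$ fails with probability at most $R^Ce^{-cmr}$. This tends to zero with $m$, since $mr\ge m^{-\epsilon}$.

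\textbf{Step 2: Existence of crossings.} Let $\mathcal E(z,n)$ be the event $\Lambda_n(z)\lr\partial\Lambda_{n+2r}(z)$. The annulus between these boxes contains $cA$ disjoint rectangles of bounded aspect ratio that join its two sides. By (R), $\mathcal E(z,n)$ fails with probability at most $e^{-cA}$.

\textbf{Step 3: Renormalization.} Call $z$ \emph{good} if $\mathcal U(z,n)$ and $\mathcal E(z,n)$ hold for all $n\in r\Z\cap[R,5R]$. This event depends only on the edges of $\Lambda_{6R}(z)$. Choosing $A$ large and then $m$ small, we make its conditional probability, given the other edges, as close to $1$ as we wish.

On $\mathcal U(z,n+r)$, the crossings in $\mathcal E(z,n)$ and $\mathcal E(z,n+r)$ are connected. So a good $z$ has an open path from $\Lambda_R(z)$ to $\partial\Lambda_{5R}(z)$ inside $\Lambda_{6R}(z)$. If $z,z'$ are good neighbors in $x+R\Z^2$, their paths are connected by $\mathcal U(z,2R)$.

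The Peierls argument for good sites now gives (1). It also shows that, with probability at least $1-Ce^{-cn}$, there is a circuit of good sites in $\Lambda_{nR}(x)\setminus\Lambda_{10R}(x)$ around $x$. In that case there is an open circuit in $\Lambda_{(n+6)R}(x)$ around $x$.

We have used only (R) and Proposition \ref{mix}. By \eqref{ES}, the latter bounds the difference between the wired and free probabilities of an edge, and this statement is preserved by duality. For $m<0$ the argument therefore applies to the dual model. Dual circuits block primal connections, which gives (2).
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}

We check the properties in Definition \ref{class}. Property (2) follows from Proposition \ref{embed} and Theorem \ref{chelkak}(2). Indeed, the two drawings differ by $O(\delta)$, and the conformal maps from the disc converge uniformly when the boundaries converge as curves. The first half of (3) is \eqref{two}.

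\emph{Spontaneous magnetization.} By Proposition \ref{arm} and monotonicity, it vanishes for $\beta\le\beta_*$. Let $m>0$ and $n=\lfloor m^{-1+\epsilon}/2\rfloor$. Proposition \ref{stable} and \eqref{onearm} give
$$\la\sigma_x\ra_\beta\le\phi_\beta[x\lr\partial\Lambda_n(x)]\le e^\ell n^{-(1/8+o(1))(1-1/\ell)}.$$
For the lower bound take $R$ from Proposition \ref{off}, and intersect three increasing events: $x\lr\partial\Lambda_{2R}(x)$, an open circuit in $\Lambda_{2R}(x)\setminus\Lambda_R(x)$, and $\Lambda_R(x)\lr\infty$. The FKG inequality, \eqref{onearm} and monotonicity in $\beta$ give $\la\sigma_x\ra_\beta\ge R^{-1/8+o(1)}$. Since $\epsilon$ and $\ell$ are arbitrary, this proves (1) and the first half of (4).

\emph{Susceptibility and correlation length.} Let $m<0$. By Proposition \ref{stable} and \eqref{two}, for $n=|x-y|_\infty\le|m|^{-1+\epsilon}/8$,
$$\la\sigma_x\sigma_y\ra_\beta\ge c_\ell\,n^{-(1/4+o(1))\ell/(\ell-1)}.$$
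For all $y$, monotonicity, \eqref{two} and Proposition \ref{off}(2) give
$$\la\sigma_x\sigma_y\ra_\beta\le\min\big\{n^{-1/4+o(1)},\,Ce^{-cn/R}\big\}.$$
Multiply by $|y-x|^k$ and sum over $y$. Letting $\epsilon\to0$ and $\ell\to\infty$ gives the second half of (4).

\emph{The critical isotherm.} For the upper bound we use the argument of \cite{CGN}. Let $n=\lceil h^{-8/15}\rceil$, and impose plus spins outside $\Lambda_n(x)$. By Lemma \ref{ineq}(1), the magnetization is concave in $h$, and truncated two-point functions are at most the free ones. Hence
$$\la\sigma_x\ra_{\beta_*,h}\le\la\sigma_x\ra^+_{\Lambda_n(x)}+h\sum_{y\in\Lambda_n(x)}\la\sigma_x\sigma_y\ra_{\beta_*}\le n^{-1/8+o(1)}+hn^{7/4+o(1)}=h^{1/15+o(1)}.$$

For the lower bound, use free boundary conditions on $\Lambda_{8n}(x)$. The field multiplies the FK weight by $\prod_{\mathcal C}\cosh(h|\mathcal C|)$, where $\mathcal C$ runs over the clusters. This factor is increasing in $\omega$. Therefore $\la\sigma_x\ra_{\beta_*,h}\ge\phi^0[\tanh(h|\mathcal C_x|)]$, where $\mathcal C_x$ is the cluster of $x$ and $\phi^0$ is the measure without field.

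Let $N$ count the sites of $\Lambda_n(x)$ connected to $\partial\Lambda_{2n}(x)$. By \eqref{onearm}, $\phi^0[N]\ge n^{15/8+o(1)}$. Using arms in disjoint boxes, $\phi^0[N^2]\le n^{15/4+o(1)}$. The Paley--Zygmund inequality then gives $N\ge\frac12\phi^0[N]$ with probability at least $n^{o(1)}$.

If in addition $x\lr\partial\Lambda_{2n}(x)$ and there is an open circuit in $\Lambda_{2n}(x)\setminus\Lambda_n(x)$, then $|\mathcal C_x|\ge N$. By the FKG inequality,
$$\la\sigma_x\ra_{\beta_*,h}\ge n^{-1/8+o(1)}\tanh\big(hn^{15/8+o(1)}\big)=h^{1/15+o(1)}.$$
This completes the proof. \qed

\section{Almost Periodic Solution of the Propagation Equation}

\subsection{One step of the KAM scheme}

It remains to verify (H). Let $|\cdot|_r$ be the norm with weight $e^{r|k|}$, and let $[f]=\hat f(0)$ be the mean. Define
$$\Gamma(\sigma)=1+\sup_{k\ne0}\frac{e^{-\sigma|k|}}{\|k\alpha\|}.$$
All matrix functions below are real. Since $U_1$ and $U_2$ are orthogonal on $L^2(\T^d;\R^2)$, we have $[(U_jB)^\top U_jB]=[B^\top B]$. Hence, for every $\beta$, $J$ and $B$,
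\begin{equation}\label{anti}
\big[(U_1B+U_2B)^\top DB\big]\quad\text{is antisymmetric.}
\end{equation}
This identity plays the role of the rotation number in \cite{LWZZ}. It shows that the counterterm $\Sigma$ introduced below is already quadratically small.

\begin{Proposition}\label{KAM}
There are $\epsilon_1,C>0$, depending only on $J^0$, with the following property. Let $0<\sigma\le r$, and suppose that
$$|J-J^0|_r+|\beta-\beta^0|+|B-I|_r\le\epsilon_1,\qquad |D_{\beta,J}B|_r\le\epsilon,\qquad \Gamma(\sigma)\epsilon\le\epsilon_1 .$$
Then there are $\beta'$ and $B'$ such that
$$|\beta'-\beta|\le C\epsilon,\qquad |B'-B|_{r-\sigma}\le C\Gamma(\sigma)\epsilon,\qquad |D_{\beta',J}B'|_{r-\sigma}\le C\Gamma(\sigma)\epsilon^2 .$$
\end{Proposition}

\begin{proof}
Let $\mathcal W$ be the Banach space of formal matrix Fourier series $W$ with zero mean and finite norm $|D^0W|_r$. Apply \eqref{symbol} with $m=0$ and $\xi_j=2\pi k\cdot\alpha_j$. It shows that $D^0$ maps $\mathcal W$ onto the functions of zero mean and finite norm $|\cdot|_r$, and that
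\begin{equation}\label{W}
|W(\cdot\pm\alpha_j)-W|_r\le C|D^0W|_r,\qquad |W|_{r-\sigma}\le C\Gamma(\sigma)|D^0W|_r .
\end{equation}

Because $P^{-1}Z$ is antisymmetric and nonzero, every constant matrix is uniquely $bZ+P\Sigma$ with $b\in\R$ and $\Sigma$ symmetric. Thus
$$(W,b,\Sigma)\longmapsto D^0W+bZ+P\Sigma$$
is an isomorphism onto the matrix functions of finite norm $|\cdot|_r$. Its inverse is bounded independently of $r$ and $\alpha$.

Let $E=D_{\beta,J}B$, and let $\mathcal N$ be as in \eqref{gauge}. By the first bound in \eqref{W}, the map
$$(W,b,\Sigma)\longmapsto\mathcal NW+b(\partial_\beta D)B+P\Sigma$$
differs from the previous one by $O(\epsilon_1)$ in norm. So we can solve
$$\mathcal NW+b(\partial_\beta D)B+P\Sigma=-E,\qquad |D^0W|_r+|b|+|\Sigma|\le C\epsilon .$$

Set $\beta'=\beta+b$ and $B'=B(I+W)$. The first two estimates follow from \eqref{W}. By \eqref{gauge} and Taylor's formula in $\beta$,
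$$D_{\beta',J}B'=-P\Sigma+E',\qquad E'=EW+b(\partial_\beta D)(BW)+O(b^2).$$
Hence $|E'|_{r-\sigma}\le C\Gamma(\sigma)\epsilon^2$.

Finally apply \eqref{anti} to $\beta'$ and $B'$. We have $U_1B'+U_2B'=2P+O(\epsilon_1)$ and $P^\top P=I$. Taking the symmetric part gives
$$|\Sigma|\le C\epsilon_1|\Sigma|+C|E'|_{r-\sigma}.$$
For small $\epsilon_1$ this yields $|\Sigma|\le C\Gamma(\sigma)\epsilon^2$, and the third estimate follows.
\end{proof}

\subsection{Finitely differentiable quasi-periodic couplings}

\begin{proof}[Proof of Theorem \ref{main}]
Let $r_j=2^{-j}$, and let $J^{(j)}$, $j\geq1$, be the Fourier truncation of $J$ to $|k|\le2^j$. Put $J^{(0)}=J^0$, $\beta_0=\beta^0$ and $B_0=I$. Then
$$|J^{(j)}-J^0|_{r_j}\le3\epsilon,\qquad |J^{(j+1)}-J^{(j)}|_{r_{j+1}}\le3\epsilon\,2^{-js},\qquad \Gamma(r_{j+1})\le C2^{j\tau}.$$
We construct $\beta_j$ and $B_j$ inductively so that
\begin{equation}\label{ind}
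|D_{\beta_j,J^{(j)}}B_j|_{r_j}\le A\epsilon\,2^{-js}.
\end{equation}
For $j=0$ the left side vanishes.

Given \eqref{ind}, apply Proposition \ref{KAM} with $r=r_j$ and $\sigma=r_{j+1}$. We obtain $\beta_{j+1}$ and $B_{j+1}$ with
$$|\beta_{j+1}-\beta_j|+|B_{j+1}-B_j|_{r_{j+1}}\le CA\epsilon\,2^{-j(s-\tau)}.$$
These bounds are summable, so the hypotheses of that proposition persist if $\epsilon$ is small. Replacing $J^{(j)}$ by $J^{(j+1)}$ gives
$$|D_{\beta_{j+1},J^{(j+1)}}B_{j+1}|_{r_{j+1}}\le CA^2\epsilon^22^{-j(2s-\tau)}+C_1\epsilon\,2^{-js},$$
where $C_1$ depends only on $J^0$. This is at most $A\epsilon\,2^{-(j+1)s}$ if $A=2^{s+1}C_1$ and $\epsilon$ is small. The induction is complete.

Since $(1+|k|)^\tau\le C2^{j\tau}e^{r_{j+1}|k|}$, we have
$$\|B_{j+1}-B_j\|_\tau\le C\epsilon\,2^{-j(s-2\tau)}.$$
As $s>2\tau$, the sequence $B_j$ converges in $\|\cdot\|_\tau$ to some $B$, and $\beta_j\to\beta_*$. In the limit, $D_{\beta_*,J}B=0$ and $|\beta_*-\beta^0|+\|B-I\|_\tau\le C\epsilon$. Thus (H) holds with $\varpi(k)=(1+|k|)^\tau$, and Theorem \ref{criterion} applies.
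\end{proof}

\subsection{Proof of the applications}

\begin{proof}[Proof of Corollary \ref{cos}]
Take $d=2$, $\alpha_1=(a_1,0)$ and $\alpha_2=(0,a_2)$. Then $\|k\alpha\|=\max_j\operatorname{dist}(k_ja_j,\Z)$, so $\alpha$ is Diophantine. With $J^0=(1,1)$ we have $\|J-J^0\|_s\le C_s|\kappa|$ for every $s$, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ap}]
A sequence $k$ has at most $\sqrt{2|k|}$ nonzero entries. The Diophantine condition therefore gives $\|k\alpha\|\ge c\exp(-C|k|^{2/3})$, and so $\log\Gamma(\sigma)\le C(1+\sigma^{-2})$.

Start from $(\beta^0,I)$, for which $|D_{\beta^0,J}I|_r\le C\epsilon$. Apply Proposition \ref{KAM} repeatedly with $\sigma_j=r/(4(j+1)^2)$, $j\ge0$, and note that $\sum_j\sigma_j<r/2$. The successive errors satisfy $\delta_0\le C\epsilon$ and
$$\delta_{j+1}\le C\Gamma(\sigma_j)\delta_j^2\le e^{C(j+1)^4}\delta_j^2.$$
Since $\sum_j2^{-j}(j+1)^4<\infty$, it follows that $\delta_j\le(C'\epsilon)^{2^j}$. Hence $\sum_j\Gamma(\sigma_j)\delta_j$ tends to zero with $\epsilon$. For small $\epsilon$, the hypotheses of Proposition \ref{KAM} thus hold at every step, and the scheme converges in $|\cdot|_{r/2}$. The limit satisfies (H) with $\varpi(k)=e^{r|k|/2}$, and Theorem \ref{criterion} applies.
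\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} J. Bourgain, On invariant tori of full dimension for 1D periodic NLS, J. Funct. Anal. 229 (2005).

\bibitem{CGN} F. Camia, C. Garban and C. M. Newman, The Ising magnetization exponent on $\Z^2$ is $1/15$, Probab. Theory Related Fields 160 (2014).

\bibitem{Ch} D. Chelkak, Ising model and s-embeddings of planar graphs, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem{CCK} D. Chelkak, D. Cimasoni and A. Kassel, Revisiting the combinatorics of the 2D Ising model, Ann. Inst. Henri Poincar\'e D 4 (2017).

\bibitem{CDHKS} D. Chelkak, H. Duminil-Copin, C. Hongler, A. Kemppainen and S. Smirnov, Convergence of Ising interfaces to Schramm's SLE curves, C. R. Math. Acad. Sci. Paris 352 (2014).

\bibitem{CIM} D. Chelkak, K. Izyurov and R. Mahfouf, Universality of spin correlations in the Ising model on isoradial graphs, Ann. Probab. 51 (2023).

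\bibitem{CS} D. Chelkak and S. Smirnov, Universality in the 2D Ising model and conformal invariance of fermionic observables, Invent. Math. 189 (2012).

\bibitem{GM} M. Gallone and V. Mastropietro, Universality in the 2d quasi-periodic Ising model and Harris--Luck irrelevance, Comm. Math. Phys. 405 (2024).

\bibitem{GHS} R. B. Griffiths, C. A. Hurst and S. Sherman, Concavity of magnetization of an Ising ferromagnet in a positive external field, J. Math. Phys. 11 (1970).

\bibitem{Gr} G. Grimmett, The Random-Cluster Model, Springer, 2006.

\bibitem{Ha} A. B. Harris, Effect of random defects on the critical behaviour of Ising models, J. Phys. C 7 (1974).

\bibitem{KC} L. P. Kadanoff and H. Ceva, Determination of an operator algebra for the two-dimensional Ising model, Phys. Rev. B 3 (1971).

\bibitem{KS} A. Kemppainen and S. Smirnov, Random curves, scaling limits and Loewner evolutions, Ann. Probab. 45 (2017).

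\bibitem{Ko} S. M. Kozlov, Ground states of quasiperiodic operators, Dokl. Akad. Nauk SSSR 271 (1983).

\bibitem{LSW} G. F. Lawler, O. Schramm and W. Werner, One-arm exponent for critical 2D percolation, Electron. J. Probab. 7 (2002).

\bibitem{Le} J. L. Lebowitz, Coexistence of phases in Ising ferromagnets, J. Stat. Phys. 16 (1977).

\bibitem{LWZZ} X. Liang, H. Wang, Q. Zhou and T. Zhou, Traveling fronts for Fisher--KPP lattice equations in almost periodic media, arXiv:2104.13805.

\bibitem{Lu} J.-M. Luck, A classification of critical phenomena on quasi-crystals and other aperiodic structures, Europhys. Lett. 24 (1993).

\bibitem{Ma1} R. Mahfouf, Crossing estimates for the Ising model on general s-embeddings, preprint (2023).

\bibitem{Ma2} R. Mahfouf, The near-critical random bond Ising model via embedding deformation, preprint (2025).

\bibitem{On} L. Onsager, Crystal statistics I. A two-dimensional model with an order-disorder transition, Phys. Rev. 65 (1944).

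\bibitem{SW} O. Schramm and D. B. Wilson, SLE coordinate changes, New York J. Math. 11 (2005).

\bibitem{Sm} S. Smirnov, Conformal invariance in random cluster models I. Holomorphic fermions in the Ising model, Ann. of Math. 172 (2010).

\bibitem{Tr} C. A. Tracy, Universality class of a Fibonacci Ising model, J. Stat. Phys. 51 (1988).

\bibitem{Wu} H. Wu, Polychromatic arm exponents for the critical planar FK-Ising model, J. Stat. Phys. 170 (2018).

\bibitem{Ya} C. N. Yang, The spontaneous magnetization of a two-dimensional Ising model, Phys. Rev. 85 (1952).

\end{thebibliography}

\end{document}
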